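\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\UU}{\mathcal U}
\newcommand{\ff}{\mathfrak f}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Blow up on a continuum and at spatial infinity for the mass critical NLS below $H^{1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite time blow up solution of the focusing mass critical nonlinear Schr\"odinger equation is known to concentrate at finitely many fixed points if it is in $H^1$, or if it is radial and in $L^2$. We show that this fails for general rough data. For the cubic equation on $\R^2$ we construct solutions, in $H^\sigma$ for all $\sigma<1/2$ and with mass arbitrarily close to that of the ground state, which split into a fixed function and one shrinking ground state whose center follows a prescribed infinite polygonal line. The set of concentration points can be any compact connected set or a whole half plane, and the bubble can also escape to infinity in finite time.
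\end{abstract}
\maketitle

\section{Introduction}
We consider the focusing mass critical NLS in two dimensions,
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u+F(u)=0,\qquad F(u)=|u|^2u,\\
u(0)=u_0\in L^2(\R^2).
\end{cases}
\end{equation}
The flow conserves the mass and, for $H^1$ data, the energy:
\[
M(u)=\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4 .
\]
It commutes with translations, rotations, phase rotations, scaling, and the Galilean and pseudo-conformal transformations. All of these preserve the mass. The ground state $Q$ is the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$. It has zero energy, and its derivatives of all orders are $O(e^{-|x|})$.

\subsection{Main results}
Our main theorem says that the center of a blow up bubble can be steered at will.

\begin{thm}\label{main}
Let $\alpha>0$, and let $(X_k)_{k\ge0}$ be any sequence of points in a closed half plane. There is a solution $u$ of \eqref{nls} which blows up at a finite time $T$, with
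\[
\|Q\|_2\le\|u_0\|_2\le\|Q\|_2+\alpha,\qquad u\in C([0,T);H^\sigma)\ \text{ for all }\sigma<\tfrac12,
\]
and there are $u^*\in L^2$ and parameters $\lambda(t)=o(T-t)$, $x(t)$, $\gamma(t)$ such that
\begin{equation}\label{decomp}
\lim_{t\to T}\Big\|u(t)-u^*-\frac{e^{i\gamma(t)}}{\lambda(t)}Q\Big(\frac{\cdot-x(t)}{\lambda(t)}\Big)\Big\|_2=0 .
\end{equation}
Moreover, there are times $t_k\uparrow T$ such that $x(t)$ is affine on each $[t_k,t_{k+1}]$ and $|x(t_k)-X_k|\le2^{-k}$.
\end{thm}

We call the limit points of $x(t)$ as $t\to T$ the concentration points of $u$.

\begin{cor}\label{cor}
Each of the following occurs for a solution as in Theorem \ref{main}.
\begin{enumerate}
\item The set of concentration points is a prescribed set $K$, where $K$ is any nonempty compact connected set, a line, or a closed half plane. If $K$ is not a point, the measures $|u(t)|^2dx$ have no limit as $t\to T$.
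\item There is no concentration point: $u(t)\to u^*$ in $L^2_{loc}$, although $M(u^*)=M(u_0)-M(Q)$.
\end{enumerate}
\end{cor}

\begin{rem}
The function $v(t,x)=t^{-1}e^{i|x|^2/4t}u(T-\frac1t,\frac xt)$ is a forward global $L^2$ solution, and $t^2|v(t,ty)|^2=|u(T-\frac1t,y)|^2$. So there are global solutions, made of radiation and one bubble, for which the velocity distribution has no limit.
\end{rem}

\begin{rem}
The exponent $1/2$ appears because the bubble is steered by waves of small mass and large momentum. We expect it to be sharp, but we have no result for $1/2\le\sigma<1$. The proof uses the cubic nonlinearity and is limited to dimension two. It says nothing about which bubbles occur for large mass, and soliton resolution with a freely moving center is not contradicted by \eqref{decomp}.
\end{rem}

\subsection{Background}
Solutions with mass below $M(Q)$ scatter \cite{D15}. For $H^1$ data with mass slightly above $M(Q)$, Merle and Rapha\"el \cite{MR} showed that a log-log blow up solution is the sum of a fixed $L^2$ function and a ground state collapsing at a fixed point. They conjectured that for every $H^1$ blow up solution
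\begin{equation}\label{conj}
|u(t)|^2dx\rightharpoonup|u^*|^2dx+\sum_{j=1}^Jm_j\delta_{a_j},\qquad m_j\ge M(Q),
\end{equation}
with $u(t)\to u^*$ in $L^2$ away from the finitely many points $a_j$.

Fan \cite{F} started the program of carrying the $H^1$ picture to the critical space $L^2$. He proved that a non-scattering radial solution with mass near $M(Q)$ converges weakly to $Q$ along a sequence of times, after rescaling, and he left the nonradial case open. Dodson \cite{D21} removed the symmetry assumption, with translation and Galilean parameters about which nothing is asserted, and he classified the solutions of mass $M(Q)$ \cite{D23}. Log-log solutions below $H^1$ are constructed in \cite{CR,FM,MMSZ}.

Two recent results have no restriction on the mass. Kwak and Kwon \cite{KK} excluded self-similar blow up in $L^2$. They also showed that a radial $L^2$ solution in dimension $d\ge2$ converges to a profile $u^*$ outside every ball $|x|\le r\sqrt{T-t}$, which gives \eqref{conj} for such solutions. Zhang \cite{Z} proved \eqref{conj} for all $H^1$ solutions in all dimensions.

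The case of nonradial rough data remained, and Corollary \ref{cor} shows that \eqref{conj} is false there, arbitrarily close to the threshold. So neither the regularity in \cite{Z} nor the symmetry in \cite{KK} can simply be dropped. To our knowledge these are the first solutions of \eqref{nls} that concentrate on an infinite set or blow up at spatial infinity. Blow up on a circle is known for a mass supercritical equation \cite{R}, by an unrelated mechanism.

Several ideas in the proof are borrowed. Solving backward from the singularity and concluding by compactness is due to Merle \cite{M}. Placing a pseudo-conformal bubble on a background that is flat near it is due to Bourgain and Wang \cite{BW}. Martel and Rapha\"el \cite{MaR} changed the scale dynamics of bubbles through their mutual interaction. The force we use is known in optics as cross-phase modulation \cite{A}, and we compute it by weakly nonlinear geometric optics, as in \cite{CDS}. Oscillating modes have been used to control the cubic NLS with an external source in \cite{S}. Here there is no source: all the controls are part of the initial datum.

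\subsection{Notation}
We write $\la x\ra=(1+|x|^2)^{1/2}$, $\|\cdot\|_p=\|\cdot\|_{L^p}$, and $(\cdot,\cdot)$ for the real $L^2$ inner product. We set $\|f\|_\Sigma=\|f\|_{H^1}+\|xf\|_2$ and
\[
d(f)=\inf_{\gamma\in\R}\|f-e^{i\gamma}Q\|_\Sigma .
\]
The relation $a\lesssim b$ means $a\le Cb$. In Section \ref{sleg} the constants are absolute. Later they may depend on everything except a small parameter $\tau$. By symmetry, the half plane in Theorem \ref{main} is $\Gamma=\{x_2\le0\}$.

\section{Preliminary}
\subsection{Local well posedness and stability}
We refer to \cite{C,T} for the following facts. Equation \eqref{nls} is locally well posed in $H^\sigma$, $0\le\sigma\le1$, and in $\Sigma$. The lifespan does not depend on the space, the flow is continuous on compact time intervals, and a solution continues as long as its $H^1$ norm is bounded.

There is $\epsilon_0>0$ such that a solution with $\|z(t_0)\|_2\le\epsilon_0$ is global, with $\|z\|_{L^4_{t,x}}\lesssim\|z(t_0)\|_2$. If $z'$ has $L^4_{t,x}$ norm $O(\epsilon_0)$ and solves \eqref{nls} up to an error $g$, then
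\begin{equation}\label{stab}
\|z-z'\|_{L^\infty L^2}\lesssim\|z(t_0)-z'(t_0)\|_2+\|g\|_{L^1L^2}.
\end{equation}
Regularity and decay persist: for all $j$,
\begin{equation}\label{pers}
\begin{aligned}
\|\nabla^jz(t)\|_2&\lesssim_j\|\nabla^jz(t_0)\|_2,\\
\||x|^je^{-i(t-t_0)\Delta}z(t)\|_2&\lesssim_j\||x|^jz(t_0)\|_2 .
\end{aligned}
\end{equation}
This follows from the Strichartz estimates and the bound $\|D^jF(z)\|_{4/3}\lesssim_j\|z\|_4^2\|D^jz\|_4$, for $D=\nabla$ and $D=x+2i(t-t_0)\nabla$.

Suppose that $z(T)=\zeta\in C_c^\infty$ and $\|\zeta\|_2\le\epsilon_0$. By the equation, all derivatives of $z$ vanish on $\{T\}\times(\R^2\setminus\supp\zeta)$. Taylor's formula gives, for all $j,m,\nu$ and $|t-T|\le1$,
\begin{equation}\label{flat}
\la x\ra^m|\partial_x^\nu z(t,x)|\le C|t-T|^j\qquad\text{for }x\notin\supp\zeta .
\end{equation}
By \eqref{pers}, $C$ is bounded by a polynomial in finitely many Schwartz seminorms of $\zeta$.

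\subsection{Frames}
A \emph{frame} is a quadruple $\ff=(\beta,T,X,v)$ with $\beta>0$, $T\in\R$ and $X,v\in\R^2$. For $t<T$ put
\[
\lambda(t)=\beta(T-t),\qquad x(t)=X-(T-t)v,\qquad s=\frac1{\beta\lambda(t)},\qquad y=\frac{x-x(t)}{\lambda(t)},
\]
so that $ds/dt=\lambda^{-2}$. The expression $\tilde u$ of a function $u$ in the frame $\ff$ is defined by
\begin{equation}\label{frame}
u(t,x)=\frac{e^{i\Theta}}{\lambda(t)}\tilde u(s,y),\qquad
\Theta=-\frac{\beta\lambda(t)|y|^2}4+\frac{v\cdot x}2-\frac{|v|^2t}4 .
\end{equation}
This is a composition of symmetries, so $u$ solves \eqref{nls} if and only if $\tilde u$ does. We write $S_\ff(t)=\lambda(t)^{-1}e^{i\Theta}Q(y)$. Up to a phase, it is the minimal mass solution which blows up at $(T,X)$.

We have $\nabla_y\Theta=-\frac\beta2(x-x(t))+\frac{\lambda v}2$. Hence, if $\beta,\lambda,\lambda|v|\le1$,
\begin{equation}\label{zframe}
\begin{aligned}
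\sum_{|\nu|\le2}|\partial_y^\nu\tilde z|&\lesssim\lambda\la x-x(t)\ra^2\sum_{|\nu|\le2}|\partial_x^\nu z|,\\
|y\tilde z|&=|x-x(t)|\,|z| .
\end{aligned}
\end{equation}

\subsection{Variational characterization of the ground state}
Write $Q_{\kappa,y_0,\gamma}=e^{i\gamma}\kappa^{-1}Q((y-y_0)/\kappa)$.

\begin{lem}\label{var}
If $\delta_0$ is small and $\inf_\gamma\|w-e^{i\gamma}Q\|_{H^1}\le\delta_0$, then $w=Q_{\kappa,y_0,\gamma}+\varepsilon$, where the parameters depend continuously on $w$, $|\kappa-1|+|y_0|\lesssim\delta_0$, and
\[
\|\varepsilon\|_{H^1}^2\lesssim|E(w)|+|M(w)-M(Q)| .
\]
\end{lem}

\begin{proof}
By the implicit function theorem, $w$ is the image of $Q+f_1+if_2$ under a symmetry with parameters $(\kappa,y_0,\gamma)$, where $f=f_1+if_2$ is $O(\delta_0)$ in $H^1$ and
\[
(f_1,|y|^2Q)=(f_1,yQ)=(f_2,Q)=0 .
\]
Let $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. Under these conditions, Weinstein's coercivity estimate \cite{W} reads
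\[
(L_+f_1,f_1)+(L_-f_2,f_2)\ge c\|f\|_{H^1}^2-C(f_1,Q)^2 .
\]
The left side equals $2\kappa^2E(w)+M(w)-M(Q)+O(\|f\|_{H^1}^3)$. Also $2(f_1,Q)=M(w)-M(Q)-\|f\|_2^2$. The lemma follows.
\end{proof}

\section{The dynamic of a soliton on a distant background}\label{sleg}
The ground state is unstable. However, a perturbation of size $\delta$ which changes the mass by only $O(\delta^2)$ needs a time of order $1/\delta$ to move it. We need this in the presence of a background $Z\in C^1([s_-,s_+];\mathcal S(\R^2))$ which is very small near the origin. Let $g=i\partial_sZ+\Delta Z+F(Z)$ and
\[
n_Z(s)=\|Z\|_\infty+\|\partial_sZ\|_\infty,\qquad
\eta_Z(s)=\big\|e^{-|y|/4}(|Z|+|\partial_sZ|)\big\|_\infty+\|g\|_\Sigma .
\]

\begin{lem}\label{leg}
There is $c_0>0$ with the following property. Let $1\le s_-<s_+$, let $\delta$ be a positive, continuous, nonincreasing function on $[s_-,s_+]$, and put $D(s)=\delta(s)+\int_s^{s_+}\delta$. Assume that on $[s_-,s_+]$
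\begin{gather}
n_Z\le c_0,\qquad\int n_Z^2\,ds\le c_0,\qquad\|yZ\|_\infty\le s,\label{h1}\\
\eta_Z\le s^{-2}\delta^2,\qquad s\delta\le1,\qquad D\le c_0.\label{h2}
\end{gather}
Let $u$ be a solution of \eqref{nls}, and suppose that $w=u-Z$ satisfies
\[
d(w(s_+))\le\delta(s_+),\qquad|M(w(s_+))-M(Q)|\le\delta(s_+)^2 .
\]
Then $u$ exists on $[s_-,s_+]$, and $d(w(s))\lesssim D(s)^{1/2}$ there.
\end{lem}

\begin{proof}
We have $iw_s+\Delta w+F(w+Z)-F(Z)=-g$. For real $\psi$ this gives
\begin{equation}\label{flux}
\Big|\frac d{ds}\int\psi|w|^2-2\int\nabla\psi\cdot\Im(\bar w\nabla w)\Big|
\lesssim\int|\psi|\big(|Z|^2|w|^2+|Z||w|^3+|g||w|\big).
\end{equation}
Define
\[
\mathcal E=\frac12\int|\nabla w|^2-\int\Big(\frac{|w+Z|^4-|Z|^4}4-\Re F(Z)\bar w\Big),
\]
and let $H=-\Delta w-F(w+Z)+F(Z)$. Then
\begin{equation}\label{energy}
\frac{d\mathcal E}{ds}=(H,ig)-\big(F(w+Z)-F(Z)-F'(Z)w,\ \partial_sZ\big).
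\end{equation}
These identities are justified for solutions in $\Sigma$ by the usual regularization.

\emph{Mass and energy.} Since $Q$ is a critical point of $E+M/2$, we have $|E(w(s_+))|\lesssim\delta(s_+)^2$. Let $B$ be a large constant. Consider an interval $[s',s_+]$ on which
\begin{equation}\label{boot}
\inf_\gamma\|w-e^{i\gamma}Q\|_{H^1}\le\delta_0,\qquad|E(w)|+|M(w)-M(Q)|\le B\delta^2 .
\end{equation}
Lemma \ref{var} gives $w=Q_{\kappa,y_0,\gamma}+\varepsilon$, with $\|\varepsilon\|_{H^1}^2\lesssim B\delta^2$ and $|Q_{\kappa,y_0,\gamma}|\lesssim e^{-|y|/2}$. Put
\[
\rho=\eta_Z+n_Z^2\|\varepsilon\|_{H^1}^2+n_Z\|\varepsilon\|_{H^1}^3 .
\]
We use $|w|^j\lesssim|Q_{\kappa,y_0,\gamma}|^j+|\varepsilon|^j$ and $\|H\|_{H^{-1}}\lesssim1$ in \eqref{flux} and \eqref{energy}, and get
\[
\Big|\frac{dM(w)}{ds}\Big|+\Big|\frac{d\mathcal E}{ds}\Big|+|\mathcal E-E(w)|\lesssim\rho .
\]
By \eqref{h1}, \eqref{h2} and the monotonicity of $\delta$,
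\[
\rho(s)+\int_s^{s_+}\rho\lesssim(1+c_0B^{3/2})\delta(s)^2 .
\]
Choosing $B$ large and then $c_0$ small improves the second bound in \eqref{boot}. From now on $\|\varepsilon\|_{H^1}\lesssim\delta$.

\emph{Scale and position.} Let $\chi\in C_c^\infty$ be radial, nonincreasing and nonzero. Put $m(w)=(\int\chi|w|^2,\int y\chi|w|^2)\in\R^3$. The function $Q_{\kappa,y_0,\gamma}$ has constant phase, so \eqref{flux} gives $|\frac d{ds}m(w)|\lesssim\delta$.

The differential of $(\kappa,y_0)\mapsto m(Q_{\kappa,y_0,0})$ at $(1,0)$ is diagonal. Its entries are $\int Q^2y\cdot\nabla\chi<0$ and $-\int y_j\chi\,\partial_j(Q^2)>0$. Hence, for $\delta_0$ small,
\[
|\kappa-1|+|y_0|\lesssim D .
\]
This improves the first bound in \eqref{boot}. So $u$ exists and \eqref{boot} holds on all of $[s_-,s_+]$.

\emph{The weighted norm.} Let $Y=\|y\varepsilon\|_2^2$. Then $Y=\|yw\|_2^2-\|yQ\|_2^2+O(D)$. By \eqref{flux} with $\psi=|y|^2$,
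\[
\Big|\frac d{ds}\|yw\|_2^2\Big|\lesssim(\delta+\eta_Z+s\delta^2)(1+Y)+n_Z^2Y\lesssim\delta+(\delta+n_Z^2)Y .
\]
Therefore $Y(s)\lesssim D(s)+c_0\sup_{[s,s_+]}Y$. This gives $Y\lesssim D$ and completes the proof.
\end{proof}

\section{An overview of the proof of Theorem \ref{main}}
\subsection{Introduction}
The bubble of our solution agrees with $S_{\ff_k}$, up to a phase and a small error, for a sequence of frames $\ff_k$. Shortly before $S_{\ff_k}$ collapses, at a very small scale $\mu$, we switch to the next frame. In the variable $y$ this multiplies $Q$ by a quadratic phase of size about $\mu$, although the velocity changes by a large amount.

A narrow wave packet of frequency $N\gg1$ which crosses the soliton acts on it as a potential, and imprints a phase that depends on the transverse variable. Two perpendicular packets, of mass about $N\mu$, produce the required quadratic phase.

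We then have to follow the old frame backward for a time about $1/\mu$. By Lemma \ref{leg}, the error in the phase must be $o(\mu)$, and the mass given to the soliton must be $o(\mu^2)$. The first is true by a factor $1/N$. The second follows from an additional conservation law of the equations for the amplitudes.

\subsection{Step 1: Stages}
\begin{definition}\label{stage}
A \emph{stage} is a triple $(\ff,\zeta,s_*)$ with the properties below. Here $\ff=(\beta,T,X,v)$ is a frame, $s_*$ exceeds a large absolute constant, $t_*$ is the time at which $s=s_*$, and $z$ is the solution with $z(T)=\zeta$.
\begin{enumerate}
\item For $t_*\le t<T$ we have $x(t)\in\Gamma$ and $\beta,\lambda,\lambda|v|\le1$.
\item $\zeta\in C_c^\infty$ and $\|\zeta\|_2<\epsilon_0$. The support of $\zeta$ lies in a finite union of open discs $B_i$, of radii $r_i$, with $\sum_ir_i/\dist(B_i,\Gamma)<1/2$.
\item For $s\ge s_*$ we have $n_{\tilde z}\le c_0/2$, $\|y\tilde z\|_\infty\le s/2$ and $\eta_{\tilde z}\le s^{-100}/2$. Also $\int_{s_*}^\infty n_{\tilde z}^2\,ds\le c_0/4$.
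\end{enumerate}
The set $\KK$ of the stage consists of all data $u(t_*)$ with $d(\tilde u(s_*)-\tilde z(s_*))\le s_*^{-20}$.
\end{definition}

The set $\KK$ is bounded and weakly closed in $\Sigma$. So it is compact in $H^\sigma$ for $0\le\sigma<1$.

\subsection{Step 2: Beams}
Fix $0<\theta\le1/10$ and then a large number $p$. For $\tau\to0$ set
\begin{equation}\label{param}
\begin{gathered}
R=\tau^{-1},\qquad\mu=\tau^p,\qquad h=N^{-1}=\mu^\theta,\\
A=(\mu/h)^{1/2},\qquad\ell=hR^2 .
\end{gathered}
\end{equation}
In a factor $R^C$, the exponent may depend on $\theta$ but \emph{never on $p$}. We take $p$ so large that $N\ge R^3$, and that each of the finitely many quantities $R^C\mu^b$ with $b=b(\theta)>0$ occurring below tends to zero.

A family of functions indexed by $\tau$ is \emph{tempered} if each of its Schwartz seminorms is bounded by some power of $1/\tau$. It is \emph{negligible} on a set if all its derivatives, with all polynomial weights, are $O(\tau^j)$ there for every $j$. By interpolation, a tempered family with $L^2$ norm $O(\tau^j)$ for every $j$ is negligible on $\R^2$.

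We write $f\in\PP$ if, for one exponent $C$ and all $\nu,m$,
\[
|\partial^\nu f(y)|\lesssim_{\nu,m}R^C\la y/R\ra^{-m}.
\]
A \emph{beam} with direction $\omega\in S^1$ and offset $c$, where $|c|\le6R^2$, is a solution of \eqref{nls} with
\[
Z(0,y)=Ae^{iN\omega\cdot y}b(y-c\omega),\qquad b\in\PP .
\]
Its center at time $s$ is $c(s)\omega$, where $c(s)=c+2Ns$.

\begin{lem}\label{beam}
A beam is global. For $|s|\le1$ it has the same form as at time $0$, with offset $c(s)$. For all $s,\nu,m$,
\begin{equation}\label{beambound}
|\partial^\nu Z(s,y)|\lesssim_{\nu,m}\frac{R^CAN^{|\nu|}}{\la s\ra}\Big\la\frac{y-c(s)\omega}{R\la s\ra}\Big\ra^{-m}.
\end{equation}
\end{lem}

In particular
\begin{equation}\label{beamsmall}
\|Z\|_2+\|yZ\|_\infty+\la s\ra n_Z(s)\lesssim R^CAN^2=o(1).
\end{equation}
If $|c(s)|\ge R^2$, then $R\la s\ra\lesssim\tau|c(s)|$. So, on time intervals of length at most a power of $1/\tau$,
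\begin{equation}\label{loc}
|c(s)|\ge R^2\ \Longrightarrow\ Z(s)\text{ is negligible on }\{|y-c(s)\omega|\ge\tau^{1/2}|c(s)|\}.
\end{equation}

\subsection{Step 3: A beam crosses the soliton}
\begin{lem}\label{kick}
Let $W,b\in\PP$, $\omega\in S^1$ and $\gamma\in\R$. There are $W',b'\in\PP$ and a tempered function $V$ on $[-\ell,\ell]\times\R^2$ with the following properties, uniformly in $\gamma$.
\begin{enumerate}
\item $\|i\partial_sV+\Delta V+F(V)\|_\Sigma\lesssim\mu^{10}$ and $\|V-e^{i\gamma}Q\|_{L^2\cap W^{1,\infty}}=o(1)$. Moreover $V$ is negligible at distance more than $R^{3/2}$ from the segment $\{c\omega:|c|\le2R^2\}$.
\item Up to negligible functions,
\begin{align*}
V(\ell)&=e^{i\gamma}(Q+\mu W)+Ae^{iN\omega\cdot y}b(y-2R^2\omega),\\
V(-\ell)&=e^{i(\gamma-2\ell)}(Q+\mu W')+Ae^{iN\omega\cdot y}b'(y+2R^2\omega).
\end{align*}
\item $\displaystyle W'-W+iQ\int_\R|b(y+\rho\omega)|^2d\rho\in h\PP$.
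\item $M(Q+\mu W')=M(Q+\mu W)+O(\mu^{10})$.
\end{enumerate}
\end{lem}

\subsection{Step 4: From one stage to the next}
Objects attached to a second stage carry the index $+$.

\begin{prop}\label{step}
Let $(\ff,\zeta,s_*)$ be a stage, and let $X_+\in\Gamma$, $0\le\sigma<1/2$ and $\epsilon>0$. There are a stage $(\ff_+,\zeta_+,s_*^+)$, with $\ff_+=(\beta_+,T_+,X_+,v_+)$, and a time $t_c\in(t_*,t_*^+)$ such that the following hold.
\begin{enumerate}
\item We have $t_c<T<T_+$, $\lambda(t_c)=\lambda_+(t_c)$ and $x(t_c)=x_+(t_c)$. The numbers
\[
T_+-t_c,\quad|x(t_c)-X|,\quad\beta_+,\quad\lambda(t_c)(1+|v_+|),\quad1/s_*^+,\quad\|z_+-z\|_{L^\infty L^2}
\]
are at most $\epsilon$.
\item Every solution with $u(t_*^+)\in\KK_+$ exists on $[t_*,t_*^+]$, and $\dist_{H^\sigma}(u(t_*),\KK)\le\epsilon$.
\item On $[t_*,t_*^+]$ such a solution satisfies
\[
\inf_\gamma\|u(t)-z(t)-e^{i\gamma}S(t)\|_2\le s_*^{-20}+\epsilon,
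\]
where $S=S_\ff$ for $t\le t_c$ and $S=S_{\ff_+}$ for $t>t_c$.
\end{enumerate}
\end{prop}

\subsection{Step 5: Conclusion}
We iterate Proposition \ref{step}. Once a stage is fixed, the backward flow from its compact set $\KK$ is continuous in $H^\sigma$, so the later stages can be made to disturb it as little as we wish. This is carried out in Section \ref{send}.

\section{Proof of Lemma \ref{beam}}
By Galilean invariance, $Z=e^{i(N\omega\cdot y-N^2s)}Y(s,y-c(s)\omega)$, where $Y$ solves \eqref{nls} with $Y(0)=Ab$. Since $\|Ab\|_2\lesssim R^CA=o(1)$, the solution $Y$ is global. Let $P(s)=e^{-is\Delta}Y(s)$. By \eqref{pers},
\[
\|\la\nabla\ra^jP\|_2+\|\la y/R\ra^jP\|_2\lesssim_jR^CA,
\]
with $C$ independent of $j$. Interpolation and the Sobolev inequality give $P(s)\in A\PP$, uniformly in $s$.

For $|s|\le R^2$ we use $ye^{is\Delta}=e^{is\Delta}(y-2is\nabla)$ and the Sobolev inequality. This gives
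\[
|\partial^\nu Y|\lesssim R^CA\la y/(R\la s\ra)\ra^{-m}.
\]
It proves the claim for $|s|\le1$, and it proves \eqref{beambound} in this range because $\la s\ra\lesssim R^2$.

For $|s|\ge R^2$, we have $e^{i|\cdot|^2/4s}\partial^\nu P\in A\PP$. The modulus of $\partial^\nu Y(s,y)$ is a constant times $|s|^{-1}$ times the modulus of the Fourier transform of this function at $y/2s$. Hence $|\partial^\nu Y|\lesssim R^CA|s|^{-1}\la y/s\ra^{-m}$, and \eqref{beambound} follows. \qed

\section{Proof of Lemma \ref{kick}}
\subsection{The equations for the amplitudes}
By rotation we may take $\omega=(1,0)$. Let $r=Ns\in[-R^2,R^2]$ be the fast time, and look for
\[
V=e^{i(\gamma+s-\ell)}\sum_{k\in\mathbb Z}U_k(r,y)\,e^{ik(Ny_1-N^2(s-\ell))}.
\]
Put $F_k=\sum_{k_1-k_2+k_3=k}U_{k_1}\overline{U_{k_2}}U_{k_3}$ and $L_k=\partial_r+2k\partial_{y_1}$. Then $V$ solves \eqref{nls} if, for all $k$,
\begin{equation}\label{modes}
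N^2(k-k^2)U_k+iNL_kU_k+(\Delta-1)U_k+F_k=0 .
\end{equation}
Write $U_0=Q+\mu P_0$ and $U_k=AP_k$ for $k\ne0$. Since $h/\mu=A^{-2}$, the system becomes
\begin{align}
L_0P_0&=ih(\Delta-1)P_0+iA^{-2}(F_0-Q^3),\label{p0}\\
L_1P_1&=ih\big[(\Delta-1)P_1+A^{-1}F_1\big],\label{p1}\\
(k^2-k)P_k&=ihL_kP_k+h^2\big[(\Delta-1)P_k+A^{-1}F_k\big],\qquad k\ne0,1.\label{pk}
\end{align}

For $k\neq0$, each monomial of $F_k$ contains a factor $AP_j$ or its conjugate, with $j\ne0$. Each monomial of $F_0-Q^3$ contains at least two such factors, or else none of them and at least one factor $\mu P_0$ or its conjugate. Write $A=hA'$ and $\mu=h\mu'$, and regard $A',\mu'\in(0,1]$ as coefficients. Using $A^{-2}\mu=h$, we see that the right sides of \eqref{p0}--\eqref{pk} are polynomials in $h$ with bounded coefficients. Also
\[
A^{-2}(F_0-Q^3)=Q\sum_{k\ne0}\big(2|P_k|^2+P_kP_{-k}\big)+\text{terms divisible by }h .
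\]

\subsection{Solution to high order}
Substitute $P_k=\sum_{j=0}^Jh^jP_k^j$, where $J$ is fixed with $\theta(J-2)\ge11$, and equate the powers of $h$ up to $h^J$. At $r=R^2$ prescribe
\[
P_0^0=W,\qquad P_1^0=e^{-i\gamma}b(y-2R^2\omega),\qquad P_0^j=P_1^j=0\quad(j\ge1).
\]
At order zero we get $P_k^0=0$ for $k\ne0,1$, and
\begin{equation}\label{order0}
P_1^0=e^{-i\gamma}b(y-2r\omega),\qquad\partial_rP_0^0=2iQ|b(y-2r\omega)|^2 .
\end{equation}
At order $j$, equations \eqref{p1} and \eqref{pk} determine the $P_k^j$ with $k\ne0$ from the lower orders. Then \eqref{p0} determines $P_0^j$. Only finitely many of these functions are nonzero.

For $k=0,1$, say that $f(r,y)$ has \emph{type $k$} if, for $|r|\le R^2$, one exponent $C$ and all $\nu,m$,
\[
|\partial_{r,y}^\nu f|\lesssim_{\nu,m}R^C\la(y-2kr\omega)/R\ra^{-m}.
\]
We claim that $P_0^j$ has type $0$, that $P_1^j$ has type $1$, and that the other $P_k^j$ have both types.

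We argue by induction on $j$. A product has every type that one of its factors has. A monomial made only of modes with index $1$ occurs only in $F_1$. A monomial made only of modes with index $0$ occurs only in $F_0$. So the monomials of $F_k$ have type $0$ if $k\ne1$, and type $1$ if $k\ne0$. Finally, solving $L_kf=f_1$ preserves type $k$, at the cost of a factor $R^2$. This proves the claim.

The errors left in \eqref{p0}--\eqref{pk} are $h^{J+1}$ times finite sums of functions of type $0$ or $1$. Returning to \eqref{modes} costs at most $N^2$. Taking the $\Sigma$ norm of the error for $V$ costs at most $NR^C$ more. So that error is $O(R^Ch^{J-2})=O(\mu^{10})$. The other assertions in (1) follow from the types and from $R^CAN=o(1)$.

A function of both types is negligible at $r=\pm R^2$. This gives (2), with $W'=P_0(-R^2)$ and with $b'$ a translate of $P_1(-R^2)$ times a constant phase. By \eqref{order0},
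\[
P_0^0(-R^2)=W-iQ\int_{|\rho|\le2R^2}|b(y+\rho\omega)|^2d\rho .
\]
Extending the integral to $\R$ changes the right side by a negligible function, which proves (3).

\subsection{The mass of the soliton}
Let $U=\sum_kU_ke^{ik\varphi}$. Taking the average over $\varphi\in[0,2\pi]$, we find
\[
\sum_k\Im(F_k\overline{U_k})=0,\qquad
\sum_kk\,\Im(F_k\overline{U_k})=\frac1{2\pi}\int_0^{2\pi}\partial_\varphi\frac{|U|^4}4\,d\varphi=0 .
\]
Apart from $iN\partial_r=i\partial_s$, the linear part of \eqref{modes} is symmetric. So both $\sum_kM(U_k)$ and $\sum_kkM(U_k)$ are conserved by \eqref{modes}. For our approximate solution they vary by $O(\mu^{10})$. The same holds for their difference $\sum_k(1-k)M(U_k)$. At $r=\pm R^2$ this difference equals $M(U_0)$ up to a negligible number. This proves (4). \qed

\section{Proof of Proposition \ref{step}}
Fix $\theta\in(0,1/10]$ with
\begin{equation}\label{theta}
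\frac{1-\theta}2>\sigma(1+\theta),
\end{equation}
and use the parameters \eqref{param}. We show that the conclusions hold when $\tau$ is small enough.

\subsection{The new frame}
Let $t_c=T-\mu/\beta$, so that $\lambda(t_c)=\mu$. Let $x_c=x(t_c)=X+O(\mu)$, and set
\[
T_+=t_c+\tau,\qquad\beta_+=\mu/\tau,\qquad v_+=(X_+-x_c)/\tau .
\]
The two frames have the same scale and center at $t_c$. On $[t_c,T_+)$ the frame $\ff_+$ satisfies the bounds in Definition \ref{stage}(1). The time $t_c$ is $s_1=1/(\beta\mu)$ in the old frame and $s_0=\tau/\mu^2$ in the new one.

By \eqref{frame}, at $t_c$ the expression of a function in the new frame is $e^{i\Phi}$ times its expression in the old frame, up to a constant phase, where
\[
\Phi(y)=-\frac{(\beta-\beta_+)\mu}4|y|^2+\frac\mu2(v-v_+)\cdot y .
\]
We also use the \emph{flat coordinates} $\mu u(t_c+\mu^2s',x_c+\mu y)$. At $t_c$, each change between these three systems is a multiplication by $e^{i\Psi}$, where $\Psi$ is a real quadratic polynomial whose nonconstant coefficients are $O(\mu R)$. Such a multiplication is bounded on $\Sigma$. It also sends the datum of a beam to the datum of a beam with the same direction and offset. Thus a beam in one system is a beam in all three, with $t_c$ as the origin of time.

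All frame times below are bounded by a power of $1/\tau$. So negligible functions remain negligible under changes of system.

\subsection{The directions}
Seen from $X$, the closure of $B_i$ subtends an angle at most $\pi r_i/\dist(B_i,\Gamma)$. These angles add up to less than $\pi/2$. So there is $\vartheta\in(0,\pi/2)$ such that the two lines through $X$ with directions
\[
\omega_1=(\cos\vartheta,\sin\vartheta),\qquad\omega_2=(-\sin\vartheta,\cos\vartheta)
\]
miss all the closed discs. Both vectors point strictly out of $\Gamma$.

We claim that for $t_*\le t\le T_+$,
\begin{equation}\label{zZ}
zZ\text{ is negligible for every beam $Z$ with direction $\omega_1$ or $\omega_2$.}
\end{equation}
Indeed, apply \eqref{beambound} and \eqref{loc} in the flat coordinates. They show that $Z$ is negligible outside the union of the disc $|x-x_c|\le2\mu R^2$ and a double cone of aperture $O(\tau^{1/2})$, with vertex $x_c$ and axis $\omega_j$. In particular $Z$ is negligible on $\supp\zeta$. If $|t-T|\le2\tau$, then $z$ is negligible off $\supp\zeta$ by \eqref{flat}. If $t\le T-2\tau$, the center of $Z$ is at distance at least $N\tau/\mu$ from $x_c$. Then $Z$ is negligible on $|x|\le R$, while $z$ is negligible on $|x|\ge R$. This proves \eqref{zZ}.

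By \eqref{loc}, the product of two beams with directions $\omega_1$ and $\omega_2$ is negligible whenever both have $|c(s)|\ge R^2$.

\subsection{The outgoing beams and the new stage}
Use the coordinates $y^j=y\cdot\omega_j$, and write $\Phi=\Phi_1(y^1)+\Phi_2(y^2)$ with $\Phi_j(0)=0$. We have $|\Phi_j|\lesssim\mu R^2$ on $[-2R,2R]$. Let $\psi,\chi\in C_c^\infty(-2,2)$ be real, with $\int\psi^2=1$ and $\chi=1$ on $[-1,1]$. Define $b_1,b_2\in\PP$ by
\begin{align*}
b_1&=\psi(y^1)\,\chi(y^2/R)\,\big(R^3-\Phi_2(y^2)/\mu\big)^{1/2},\\
b_2&=\psi(y^2)\,\chi(y^1/R)\,\big(R^3-\Phi_1(y^1)/\mu\big)^{1/2}.
\end{align*}
Then, up to a negligible function,
\begin{equation}\label{design}
Q\sum_{j=1,2}\int_\R|b_j(y+\rho\omega_j)|^2d\rho=(2R^3-\Phi/\mu)\,Q .
\end{equation}

Let $Z_1^+,Z_2^+$ be the solutions given in the new frame by
\begin{align*}
Z_1^+(s_0+4\ell)&=Ae^{iN\omega_1\cdot y}b_1(y-2R^2\omega_1),\\
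Z_2^+(s_0+2\ell)&=Ae^{iN\omega_2\cdot y}b_2(y-2R^2\omega_2).
\end{align*}
By Lemma \ref{beam}, at time $s_0$ they are beams with offsets $-6R^2$ and $-2R^2$. In the original variables, \eqref{loc} shows that $Z_j^+(T_+)$ is negligible outside a disc of radius comparable to $\tau^{1/2}N\tau/\mu$. The distance from this disc to $\Gamma$ is comparable to $N\tau/\mu$.

Let $B_j'$ be the concentric disc of three times the radius. Let $\chi_j\in C_c^\infty(B_j')$ be a standard cutoff, equal to $1$ on the smaller disc. Fix $\chi_0\in C_c^\infty(\bigcup B_i)$ equal to $1$ near $\supp\zeta$, and set
\[
\zeta_+=\chi_0z(T_+)+\chi_1Z_1^+(T_+)+\chi_2Z_2^+(T_+).
\]
This function is tempered. For small $\tau$ it satisfies Definition \ref{stage}(2), with the discs $B_i,B_1',B_2'$. Also $\|\zeta_+-z(T_+)\|_2=o(1)$, so $\|z_+-z\|_{L^\infty L^2}=o(1)$ by \eqref{stab}.

From the time $s=s_0+4\ell$ until $T_+$, the sum $z+Z_1^++Z_2^+$ solves \eqref{nls} up to a negligible error. At $T_+$ it differs from $\zeta_+$ by a negligible function. By \eqref{stab}, \eqref{pers} and interpolation,
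\begin{equation}\label{zplus}
z_+-z-Z_1^+-Z_2^+\ \text{ is negligible on this time interval.}
\end{equation}

Next, $\dist(\supp\zeta_+,\Gamma)\gtrsim1$, and in the new frame $\lambda_+=1/(\beta_+s)$ and $T_+-t=1/(\beta_+^2s)$. We apply \eqref{zframe} and \eqref{flat} to $z_+$. On $\supp\zeta_+$ we use instead that $|y|\gtrsim\beta_+s$. This gives an exponent $j_0=j_0(p)$ such that, for $s\ge s_0$,
\[
n_{\tilde z_+}\le\tau^{-j_0}s^{-1},\qquad\|y\tilde z_+\|_\infty\le\tau^{-j_0},\qquad\eta_{\tilde z_+}\le\tau^{-j_0}s^{-101}.
\]
Take $s_*^+=\tau^{-q}$ with $q=3p+2j_0+1$. Then $(\ff_+,\zeta_+,s_*^+)$ is a stage, and assertion (1) of the proposition holds.

\subsection{From $t_*^+$ back to the crossing}
Let $u(t_*^+)\in\KK_+$. In this subsection and the next we work in the new frame, and omit the tildes. We apply Lemma \ref{leg} on $[s_0+4\ell,s_*^+]$ with $Z=z_+$ and the constant function $\delta=C(s_*^+)^{-10}$.

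By \eqref{zframe}, the old background satisfies $n_z\lesssim\lambda_+\le\mu$ and $\|yz\|_\infty\lesssim1$. In particular $\int n_z^2\,ds\lesssim\tau$. Together with \eqref{beamsmall} and \eqref{zplus}, this gives \eqref{h1}.

By \eqref{flat} and \eqref{loc}, the three functions $z,Z_1^+,Z_2^+$ are negligible on $|y|\le R$. So $\eta_Z=O(\tau^j)$ for every $j$. Since $D\lesssim(s_*^+)^{-9}$, \eqref{h2} holds.

We obtain $d(u-z_+)\lesssim(s_*^+)^{-4}\le\mu^{10}$ on the whole interval. Hence, for some $\gamma$,
\begin{equation}\label{after}
u(s_0+4\ell)=e^{i\gamma}Q+(z+Z_1^++Z_2^+)(s_0+4\ell)+O_\Sigma(\mu^{10}).
\end{equation}

\subsection{Through the crossing}
Apply Lemma \ref{kick} with the data $(0,b_1,\omega_1,\gamma)$, and translate time to $I_1=[s_0+2\ell,s_0+4\ell]$. This gives $V_1$, $W_1$ and $b_1'$. Apply it again with $(W_1,b_2,\omega_2,\gamma-2\ell)$, on $I_2=[s_0,s_0+2\ell]$. This gives $V_2$, $W_2$ and $b_2'$.

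Let $Z_j^-$ be the solution equal to $Ae^{iN\omega_j\cdot y}b_j'(y+2R^2\omega_j)$ at the left end of $I_j$. At time $s_0$, the solutions $Z_1^-$ and $Z_2^-$ are beams with offsets $-6R^2$ and $-2R^2$. Define
\[
u_{app}=V_1+Z_2^++z\quad\text{on }I_1,\qquad u_{app}=V_2+Z_1^-+z\quad\text{on }I_2 .
\]
The two definitions agree at $s_0+2\ell$ up to a negligible function.

On $I_1$, the center of $Z_2^+$ is at distance at least $2R^2$ from the line $\R\omega_1$. On $I_2$, the center of $Z_1^-$ is at distance at least $2R^2$ from $\R\omega_2$. Also $z$ is negligible on $|y|\le3R^2$. By Lemma \ref{kick}(1), \eqref{loc} and \eqref{zZ}, the product of any two different summands of $u_{app}$ is therefore negligible. So $u_{app}$ solves \eqref{nls} up to $O_\Sigma(\mu^{10})$, and it is bounded in $W^{1,\infty}$.

The difference $f=u-u_{app}$ satisfies
\[
(i\partial_s+\Delta)f=-\big(F(u_{app}+f)-F(u_{app})\big)+O_\Sigma(\mu^{10}).
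\]
The intervals have length $o(1)$. The Strichartz estimates for $f$, $\nabla f$ and $yf$, together with \eqref{after} and a continuity argument, show that $u$ exists on $I_1\cup I_2$ and that $\|f\|_\Sigma\lesssim\mu^{10}$ there. In particular
\[
u(s_0)=e^{i(\gamma-4\ell)}(Q+\mu W_2)+(z+Z_1^-+Z_2^-)(s_0)+O_\Sigma(\mu^{10}).
\]
By Lemma \ref{kick}(3) and \eqref{design}, modulo $\mu h\PP$,
\[
Q+\mu W_2=(1+i\Phi-2i\mu R^3)Q=e^{i(\Phi-2\mu R^3)}Q .
\]
By Lemma \ref{kick}(4), $M(Q+\mu W_2)=M(Q)+O(\mu^{10})$.

We now pass to the old frame, which removes the factor $e^{i\Phi}$. There, $w=u-z-Z_1^--Z_2^-$ satisfies
\begin{equation}\label{before}
d(w(s_1))\le R^C\mu h,\qquad|M(w(s_1))-M(Q)|\lesssim\mu^{10}.
\end{equation}

\subsection{From the crossing back to $t_*$}
In the old frame, apply Lemma \ref{leg} on $[s_*,s_1]$ with
\[
Z=z+Z_1^-+Z_2^-,\qquad\delta(s)=R^C\mu h+s^{-49}.
\]
The conditions at $s_1$ follow from \eqref{before}. Condition \eqref{h1} follows from Definition \ref{stage}(3) and \eqref{beamsmall}.

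On this interval both beams have $c(s)\le-2R^2$. So they are negligible on $|y|\le R$, and their product is negligible. By \eqref{zZ}, $Z$ solves \eqref{nls} up to a negligible error. Hence
\[
\eta_Z\le\tfrac12s^{-100}+O(s_1^{-101})\le s^{-2}\delta^2 .
\]
Since $s_1=1/(\beta\mu)$, both $s\delta(s)$ and $D(s)$ are at most $2s^{-48}+o(1)$. Thus \eqref{h2} holds. Because $s_*$ is large, we conclude that
\[
d(w(s))\le Cs_*^{-24}+o(1)\le s_*^{-20}\qquad\text{on }[s_*,s_1].
\]
So, in the original variables, $u(t_*)-Z_1^-(t_*)-Z_2^-(t_*)\in\KK$.

At time $t_c$ we have $\|Z_j^-\|_2\lesssim R^CA$ and $\|\nabla Z_j^-\|_2\lesssim R^CAN/\mu$. By \eqref{pers}, the same bounds hold at time $t_*$. By interpolation and \eqref{theta},
\[
\|Z_j^-(t_*)\|_{H^\sigma}\lesssim R^C\mu^{\frac{1-\theta}2-\sigma(1+\theta)}=o(1).
\]
This proves (2). Assertion (3) follows from the estimates obtained on the three time intervals, since every beam is $o(1)$ in $L^2$. \qed

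\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{send}
\begin{proof}[Proof of Theorem \ref{main}]
Assume $\alpha<1$, and fix positive numbers $\sigma_k\uparrow1/2$. Stage $0$ consists of a frame $\ff_0=(1,T_0,X_0,0)$, the function $\zeta_0=0$, and a number $s_*$ so large that $s_*^{-20}\le\alpha/2$. We choose $T_0$ so that the corresponding time $t_0^*$ is $0$.

Suppose that stage $k$ is constructed, with frame $\ff_k=(\beta_k,T_k,X_k,v_k)$, background $z_k$, time $t_k^*$ and set $\KK_k$. Suppose also that all solutions with $u(t_k^*)\in\KK_k$ exist on $[0,t_k^*]$. Let $\UU_k$ be the set of these solutions. It is compact in $C([0,t_k^*];H^\sigma)$ for $0\le\sigma<1$.

By compactness and the continuity of the flow, there is $\epsilon_k\le2^{-k}$ with the following property. If $u(t_k^*)$ is within $\epsilon_k$ of $\KK_k$ in $H^{\sigma_k}$, then $u$ exists on $[0,t_k^*]$ and
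\begin{equation}\label{near}
\dist(u,\UU_k)\le2^{-k-2}\alpha\quad\text{in }C([0,t_k^*];H^{\sigma_k}).
\end{equation}
We apply Proposition \ref{step} with $X_{k+1}$, $\sigma_k$ and $\epsilon_k$. This gives stage $k+1$ and a time $t_k:=t_c$. Every $u\in\UU_{k+1}$ satisfies \eqref{near}.

The sequences $T_k$, $t_k$ and $t_k^*$ increase to the same finite limit $T$. The backgrounds $z_k$ converge in $L^\infty L^2$ to a continuous function $z_\infty$. Put $u^*=z_\infty(T)$.

Pick $u_n\in\UU_n$. For $n\ge k$, iterating \eqref{near} shows that $u_n$ is within $2^{-k-1}\alpha$ of the compact set $\UU_k$ in $C([0,t_k^*];H^{\sigma_k})$. So $(u_n)$ is totally bounded in $C([0,t_m^*];H^{\sigma_m})$ for every $m$. A diagonal subsequence converges, locally uniformly on $[0,T)$ and in every $H^\sigma$ with $\sigma<1/2$, to a function $u$. By local well posedness $u$ is a solution. Taking $k=0$ gives $\|u_0\|_2\le\|Q\|_2+\alpha$.

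On $[t_{k-1},t_k]$, with $t_{-1}=0$, let $\lambda(t)$, $x(t)$ and $S(t)$ be those of the frame $\ff_k$. By Proposition \ref{step}(1), $x(t)$ is continuous and piecewise affine, and $|x(t_k)-X_k|\le2^{-k}$. Also $\lambda(t)\le\beta_k(T-t)$ on this interval, so $\lambda(t)=o(T-t)$.

On $[0,t_{k+1}^*]$, the solution $u$ is within $2^{-k-1}$ of $\UU_{k+1}$ in $L^\infty L^2$. By Proposition \ref{step}(3),
\[
\inf_\gamma\|u(t)-u^*-e^{i\gamma}S(t)\|_2\to0\qquad\text{as }t\to T .
\]
Up to a function of time, the phase in $S(t)$ is $-\beta_k\lambda|y|^2/4+\lambda v_k\cdot y/2$. Its coefficients tend to zero, again by Proposition \ref{step}(1). This proves \eqref{decomp}.

Since $\lambda(t)\to0$, the bubble tends weakly to zero. Hence $M(u_0)=M(u^*)+M(Q)$, and $u(t)$ has no strong $L^2$ limit as $t\to T$. So $u$ blows up at time $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The concentration points are the limit points of the segments $[X_k,X_{k+1}]$ as $k\to\infty$. By \eqref{decomp},
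\[
|u(t)|^2dx-|u^*|^2dx-M(Q)\delta_{x(t)}\to0
\]
against continuous functions with compact support. So the measures $|u(t)|^2dx$ have no limit if there are two concentration points.

Let $K$ be compact and connected. For every $j$, any two points of $K$ are joined by a finite chain in $K$ with steps at most $1/j$. Form the sequence $(X_k)$ from such chains for $j=1,2,\dots$, where the $j$-th chain visits a $1/j$-net of $K$ and starts where the previous one ends. The limit points of the segments are then exactly the points of $K$.

For a line, take $X_k=((-1)^kk,0)$. For the half plane $\Gamma$, take a dense sequence in $\Gamma$. Other lines and half planes follow by symmetry. For (2), take $X_k=(k,0)$.
\end{proof}

\end{document}
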